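\documentclass[11pt,reqno,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.41cm]{geometry}
\usepackage{titlesec}
\titleformat{\section}{\large\bfseries\filcenter}{\thesection}{1em}{}
\titleformat{\subsection}{\bfseries}{\thesubsection}{1em}{}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\Dir}{\mathsf{D}}
\newcommand{\f}{\mathfrak{f}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
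\newcommand{\cC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\begin{center}
{\Large\bf A GENERALIZED RAY WITHOUT SINGULARITIES\\[3mm]
AND THE HADAMARD CONDITION\\[3mm]
FOR DIRAC FIELDS WITH MIT BOUNDARY CONDITIONS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{4mm}

\begin{abstract}
We show that the converse of the Melrose--Sj\"ostrand theorem on propagation of singularities is false. We construct a smooth globally hyperbolic spacetime with timelike boundary and a generalized bicharacteristic between whose endpoints the causal propagator is microlocally $C^\infty$. This holds for Dirac fields with MIT or chiral boundary conditions and for scalar fields with Dirichlet or Neumann boundary conditions. It follows that on this spacetime no state has a two-point distribution whose wave front set is the whole positive frequency relation defined by generalized rays. The spacetime can be an arbitrarily small, compactly supported perturbation of half-Minkowski space.
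\end{abstract}

\tableofcontents

\section{Introduction}

On a globally hyperbolic spacetime without boundary, the singularities of a free field are known exactly. The wave front set of the causal propagator consists of all pairs of null covectors lying on a common geodesic \cite{DH}, and a state is Hadamard when its two-point distribution retains the positive frequency half of this set \cite{Rad}. Models with reflecting walls, such as the MIT bag or a Casimir cavity, call for the same description on spacetimes with a timelike boundary \cite{AFS}. Causal propagators are available there for Dirac fields \cite{GM,DGM} and for scalar fields \cite{CS,CDJ}.

Following the work on anti-de Sitter spacetimes in \cite{Wro,GW}, Drago, Ginoux and Murro \cite[Section 3.5]{DGM} call a state Hadamard when
\begin{equation}\label{eq:Had}
\WF_b(\omega^{(2)})=\{(p,p',\zeta,-\zeta')\ |\ (p,\zeta)\sim(p',\zeta'),\ \zeta\rhd0\}\,.
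\end{equation}
Here $\sim$ means that the two covectors are joined by a generalized broken bicharacteristic, and $\zeta\rhd 0$ means that $\zeta$ is future directed. Their main theorem asserts that such a state exists for MIT boundary conditions on every globally hyperbolic spin spacetime with timelike boundary, provided a theorem on propagation of singularities holds. Costeri, Dappiaggi and Ju\'arez-Aubry \cite{CDJ} have recently proved the corresponding equality for the scalar Robin propagator, assuming that all reflections are transversal and do not accumulate. Contini and Strohmaier \cite{CS} construct scalar Dirichlet states on general backgrounds, with a condition that prescribes only the sign of the frequency.

An equality such as \eqref{eq:Had} has two halves. The theorem of Melrose and Sj\"ostrand \cite{MS1,MS2} says that singularities travel only along generalized bicharacteristics. The converse says that every generalized bicharacteristic transports singularities. It is known for limits of rays with finitely many transversal reflections \cite[Section 24.5]{Hor}. At a point of infinite order contact with the boundary, however, rays can branch, as Taylor discovered \cite{Tay}, \cite[Example 24.3.11]{Hor}. To our knowledge the converse has remained open for such rays. A related gap, at the level of energy estimates, is pointed out by Burq, Dehman and Le Rousseau \cite{BDLR}.
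\medskip

The purpose of this paper is to show that the converse fails, and that it fails by infinitely many derivatives.

\begin{theorem}\label{thm:main}
There exist a four-dimensional globally hyperbolic spin manifold $(\M,g)$ with timelike boundary and a generalized bicharacteristic in the sense of Melrose and Sj\"ostrand, joining two covectors $(p_-,\zeta_-)$ and $(p_+,\zeta_+)$ over the interior of $\M$, with the following properties.
\begin{enumerate}[(i)]
\item Let $\G$ be the causal propagator of the Dirac operator with MIT or chiral boundary conditions, or of $\Box_g-m^2$, $m\ge0$, with Dirichlet or Neumann boundary conditions. Then
\[
\pm(p_+,p_-,\zeta_+,-\zeta_-)\notin\WF(\G)\,,
\]
where the sign acts on the covectors.
\item No state of any of these fields has a two-point distribution satisfying \eqref{eq:Had}.
\end{enumerate}
\end{theorem}

By Corollary \ref{cor:compact}, the same happens for arbitrarily small, compactly supported perturbations of half-Minkowski space.

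\begin{remarks}
\begin{enumerate}
\item The conclusion of \cite[Theorem 1.1]{DGM} is false on this spacetime, whatever the status of its hypothesis. On a general background, \eqref{eq:Had} has to be weakened to an inclusion or to a condition like that of \cite{CS}.
\item The generalized broken bicharacteristics of \cite{Vasy} may creep along a convex obstacle, and smooth diffraction theory already excludes such rays. Our ray belongs to the smaller class of Melrose and Sj\"ostrand, so the theorem holds for either meaning of $\sim$.
\item Part (i) is much stronger than saying that the ray transports no energy at high frequency. It also excludes singularities which have been weakened by any finite number of derivatives at the branching point.
\end{enumerate}
\end{remarks}

The proof runs as follows. Our spacetime is a plane-fronted wave. By the classical null reduction \cite{DBKP}, a field of frequency $1/h$ in the null direction solves a Schr\"odinger equation on a half-plane. Let $\eta$ be the momentum parallel to the wall. The ray has $\eta=0$ and crosses a sequence of ever smaller \emph{stages}, which accumulate at the null time $s=0$. A stage contains two \emph{detectors} (Section \ref{sec:det}), which raise $\eta$ in proportion to the phase space distance from the ray. Between them lies a \emph{telescope} made of three reflections (Section \ref{sec:tel}), which converts a small value of $\eta$ into a large distance. A wave therefore acquires positive $\eta$, unless it stays in a cell around the ray that shrinks from stage to stage. Once the cell is smaller than a Planck cell, the uncertainty principle gains a power of $h$ at each stage, in the spirit of hyperbolic dispersion estimates \cite{NZ}. Thus the wave reaches $s=0$ with $\eta>0$, up to $O(h^\infty)$. The mirror image of the construction is placed in $s>0$, and it lets through only waves with $\eta<0$ (Section \ref{sec:bar}). In Section \ref{sec:QFT} we build the spacetime, reduce the field equations to this model and prove Theorem \ref{thm:main}.

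\subsection*{Notation and convention}
\begin{itemize}
\item[-] Metrics have signature $(-,+,+,+)$. Clifford multiplication satisfies $\gamma(Z)^2=-g(Z,Z)$.
\item[-] Points of $T^*\RR^2$ are written $z=(w,y,\eta)$ with $w=(x,\xi)$.
\item[-] $\one_{\le a}$, $\one_{\ge a}$ and $\one_{[a,a']}$ are spectral projections of $\hat\eta=-ih\partial_y$.
\item[-] $O(\varepsilon^\infty)$ means bounded by $C_N\varepsilon^N$ for every $N$. For operators it refers to the norm on $L^2$.
\item[-] Over the interior, $\WF_b$ is the usual wave front set $\WF$.
\end{itemize}

\section{A momentum barrier for Schr\"odinger operators on a half-plane}

In this section we construct smooth coefficients for which a Schr\"odinger equation transmits only $O(h^\infty)$ from $\{\eta\ge-\theta\}$ to $\{\eta\le\theta\}$, although a classical trajectory with $\eta=0$ goes through. We first collect the analytic tools, then treat the parts of a single stage, and finally join infinitely many stages.

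\subsection{Well-posedness of the Cauchy problem}

Fix an orthogonal projection $\Pi$ and a Hermitian matrix $\Lambda$ on $\CC^d$. On $\cH=L^2(\{x>0\}\times\RR_y;\CC^d)$ we consider $ih\partial_s\psi=H(s)\psi$, where
\begin{equation}\label{eq:H}
H(s)=-\frac{h^2}{2}(\partial_x^2+b\,\partial_y^2)+\big(F(s)-c(s)y\big)x+e(s)\big((x-q(s))\hat\eta+h\Lambda\big)\,,
\end{equation}
with the boundary condition
\begin{equation}\label{eq:bc}
\Pi\psi|_{x=0}=0\,,\qquad(1-\Pi)\partial_x\psi|_{x=0}=0\,.
\end{equation}
The functions $F,c,e$ and the product $eq$ are real and smooth. The real constant $b$ equals $1$ unless stated otherwise. Let $\cN=1-h^2\Delta+x^2+y^2$, with the boundary condition \eqref{eq:bc}. A \emph{weak solution} is a locally bounded $\cH$-valued function which satisfies the equation when tested against the domain $D(\cN)$.

\begin{lemma}\label{lem:wp}
Weak solutions, with or without an integrable source, are determined by their initial value. They are given by Duhamel's formula with a strongly continuous unitary propagator $U(s,s')$. If $e=0$, then $\cN^{1/2}U(s,s')\cN^{-1/2}$ is bounded, uniformly for $h\le1$ and for bounded times and coefficients.
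\end{lemma}

\begin{proof}
This is the usual commutator argument, \textit{cf.} \cite{FL}. The term with $\Lambda$ is bounded and can be added by a Dyson series, so let $\Lambda=0$. Then $H$ is symmetric and $\cN$-bounded, and $H-\cN/2$ is scalar and contains no $x$-derivative. An integration by parts, in which the boundary terms vanish by \eqref{eq:bc}, gives
\[
|\operatorname{Im}\langle H\varphi,\cN\varphi\rangle|\le Ch\langle\cN\varphi,\varphi\rangle\,,\qquad\varphi\in D(\cN)\,.
\]
Galerkin approximation by eigenfunctions of $\cN$ and Gronwall's lemma now give solutions with values in $D(\cN^{1/2})$, obeying the stated bound. Their norm is conserved. If $\psi$ is any weak solution and $\varphi=(1+\varepsilon\cN)^{-1}\psi$, the same inequality gives $|\partial_s\langle\psi,\varphi\rangle|\le C\varepsilon\langle\cN\varphi,\varphi\rangle\le C\langle\psi,\varphi\rangle$. This proves uniqueness.
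\end{proof}

On an interval where $c=0$, the propagator commutes with $\hat\eta$. It is then the direct integral over $\eta$ of propagators on the half-line.

\subsection{Coherent states and propagation of singularities}

We extend $\psi\in\cH$ to $\RR^2$ by $\psi(-x,y)=(1-2\Pi)\psi(x,y)$, and so regard $\cH$ as a subspace of $L^2(\RR^2;\CC^d)$. Let $\phi_z$ be the normalized Gaussian of width $\sqrt h$ centred at $z$. For a set $Z\subset\RR^4$ invariant under $w\mapsto-w$, the operator
\[
T_Z=(2\pi h)^{-2}\int_Z|\phi_z\rangle\langle\phi_z|\,dz
\]
acts on $\cH$. It satisfies $0\le T_Z\le1$ and $T_Z+T_{Z^c}=1$. We use the same notation in one variable. In particular, for $W\subset\RR^2_w$ the operator $T_W=T_{W\times\RR^2}$ acts only on $x$ and commutes with $\hat\eta$.

If $S$ is an operator on $\cH$, extended by zero on $\cH^\perp$, let $k_S(z',z)$ be the norm of the matrix $\langle\phi_{z'},S\phi_z\rangle$. We need three elementary estimates:
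\begin{align}
\|T_{Z'}ST_Z\|&\le Ch^{-2}\|k_S\|_{L^2(Z'\times Z)}\,,\label{eq:HS}\\
\|T_Z\one_I\|&\le e^{-\delta^2/2h}\quad\text{if $\operatorname{dist}(\eta,I)\ge\delta$ on $Z$}\,,\label{eq:tail}\\
\|\one_{[-\delta,\delta]}T_{\{|y|\le L\}}\|&\le C(\delta L/h)^{1/2}\,.\label{eq:unc}
\end{align}
The first is a Hilbert--Schmidt bound. For the second, use $T_Z^2\le T_Z$ and dominate $T_Z$ by a function of $\hat\eta$, namely a Gaussian convolution of an indicator function. The third is the uncertainty principle. It follows by computing, in the variable $y$, the trace of $\one_{[-\delta,\delta]}T_{\{|y|\le L\}}\one_{[-\delta,\delta]}$.

For the rest of this subsection fix $f,c\in C_c^\infty((0,t_1))$, and consider \eqref{eq:H} with $e=0$ and $F=af$. Here $a$ and $b$ are real parameters and the time variable is called $t$. Let $S_{a,b}$ be the propagator from $0$ to $t_1$.

\begin{definition}\label{def:traj}
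A \emph{trajectory} is a Lipschitz curve $(x,y,\eta)$ on $[0,t_1]$, with $x\ge0$, such that
\[
\dot y=b\eta\,,\qquad\dot\eta=cx\,,\qquad\ddot x=cy-af+\nu\,,\qquad\Big|\frac{d}{dt}|\dot x|\Big|\le|cy-af|\,.
\]
Here $\nu\ge0$ is a measure supported in $\{x=0\}$, and $|\dot x|$ is required to agree almost everywhere with a Lipschitz function. We put $z(t)=(x,\dot x,y,\eta)$ and say that the trajectory \emph{joins} $z(0)$ to $z(t_1)$, both taken up to $w\mapsto-w$.
\end{definition}

For bounded $b$, Gronwall's lemma gives $|z(t)|+|a|\le C(|z(t')|+|a|)$ for all $t,t'$. Hence a sequence of trajectories with bounded parameters and initial points has a uniformly convergent subsequence. The limit is a trajectory, because $x$ is convex up to a $C^2$ term and so the derivatives $\dot x$ converge almost everywhere. Near the two ends $x$ is the modulus of an affine function, so the endpoints converge as well. All this remains true if $c$ converges along the sequence.

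We shall use the following theorem.

\begin{theorem}[Melrose--Sj\"ostrand \cite{MS1,MS2}]\label{thm:MS}
Let $P$ be a second order differential operator with smooth coefficients and real principal symbol on a manifold with non-characteristic boundary. Let $\Psi$ be an extendible distribution with $P\Psi=0$, satisfying the Dirichlet or the Neumann condition. In any open conic set where the Hamilton field, and at glancing points the gliding field, are not radial, $\WF_b(\Psi)$ is a union of maximally extended generalized bicharacteristics.
\end{theorem}

For the Dirichlet condition see also \cite[Theorem 24.5.3]{Hor}. Recall from \cite[Section 24.3]{Hor} that a generalized bicharacteristic has isolated transversal reflections. At all other times it is differentiable. Its derivative is the Hamilton field at interior and diffractive points, and the gliding field at the remaining glancing points.

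\begin{proposition}\label{prop:kernel}
Let $b_0>0$ and let $\cC$ be a closed cone of triples $(z',z,a)$. Assume that for $(z',z,a)\in\cC\setminus0$ and $b\in[0,b_0]$ no trajectory joins $z$ to $z'$. Then for every $N$
\[
k_{S_{a,b}}(z',z)\le C_N\Big(\frac{h}{|z|^2+|z'|^2+a^2}\Big)^N\qquad\text{on }\cC\setminus0\,,
\]
uniformly in $h>0$ and $b\in[0,b_0]$.
\end{proposition}

\begin{proof}
The problem is invariant under $(z',z,a,h)\mapsto(\rho z',\rho z,\rho a,\rho^2h)$. So it suffices to prove a uniform bound $O(h^\infty)$ on the unit sphere of $\cC$. The components decouple, and we may take $d=1$. We pass to a homogeneous problem by the usual device of a lacunary sum.

Suppose that the bound fails. Then there are $N$, numbers $h_j>0$ with $h_{j+1}\le h_j/2$, and points $(z_j',z_j,a_j,b_j)\to(z',z,a_*,b_*)$ such that
\[
m_j(a,b):=\langle\phi_{z_j'},S_{a,b}\phi_{z_j}\rangle\qquad(h=h_j)
\]
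satisfies $|m_j(a_j,b_j)|\ge h_j^N$. By compactness, no trajectory joins $z$ to $z'$ when $(a,b)$ lies in some neighbourhood of $(a_*,b_*)$. Let $\omega\ge0$ be a test function supported there and equal to $1$ near $(a_*,b_*)$. Let $\psi_j(t,x,y;a,b)$, $t\in\RR$, be the solution whose value at $t=0$ is the projection of $\phi_{z_j}$ to $\cH$. The distribution
\[
\Psi=\sum_je^{-iv/h_j}\,\omega\,\overline{m_j}\,\psi_j
\]
in the variables $(t,v,x,y,a,b)$ satisfies the boundary condition and
\[
\big(-2\partial_t\partial_v+\partial_x^2+b\,\partial_y^2+2(af-cy)x\,\partial_v^2\big)\Psi=0\,.
\]
We apply Theorem \ref{thm:MS} to covectors whose $dv$-component is negative, normalized to be $-1$. There $t$ is a parameter along the flow, so the fields are not radial, and $a,b$ are constant along the flow. Each generalized bicharacteristic projects to a trajectory. Indeed, the Dini derivatives of $|\xi|$ are bounded by $|cy-af|$. Moreover $\xi-\int(cy-af)$ jumps upwards at reflections, has derivative $0$ at interior and diffractive points, and has derivative $af-cy\ge0$ at the other glancing points.

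For $t$ near $0$ the $\psi_j$ are explicit sums of two free Gaussians. Hence a normalized covector in $\WF_b(\Psi)$ over $t=0$ has $(x,\xi,y,\eta)=z$, up to $w\mapsto-w$. By Theorem \ref{thm:MS}, no normalized covector in $\WF_b(\Psi)$ over $t\ge t_1$ lies on the reflected free flight issued from $z'$ at time $t_1$, whatever its other components are.

Now pair $\Psi$ with $\chi_1(v)\chi_2(t)e^{-iv/h_j}$ times the free evolution of $\phi_{z_j'}$ from time $t_1$, integrating also over $(a,b)$. Here $\chi_1,\chi_2$ are test functions of integral one and $\supp\chi_2\subset(t_1,t_1+1)$. This test function is a wave packet concentrated on a compact set of the covectors just excluded. So the pairing is $O(h_j^\infty)$. On the other hand, the terms of $\Psi$ with index different from $j$ contribute $O(h_j^\infty)$ after the integration in $v$, and the $j$-th term contributes $\int\omega|m_j|^2\,da\,db$. This integral is therefore $O(h_j^\infty)$. By Duhamel's formula and Lemma \ref{lem:wp}, $|\nabla_{a,b}m_j|\le C/h_j$. This contradicts $|m_j(a_j,b_j)|\ge h_j^N$.
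\end{proof}

\subsection{The detector}\label{sec:det}

We now take $a=0$ and $t_1=3$. If $c\ge0$, then $\eta$ increases along every trajectory which is away from the wall at a time when $c>0$. This misses the trajectories with $w=0$ and $y<0$, which are pressed against the wall. A small negative part of $c$ lifts them off, and the virial identity shows that they too gain momentum.

\begin{lemma}\label{lem:detcl}
There are $c_0\in C_c^\infty((0,3))$, $b_0>0$ and $C_0\ge1$ such that every trajectory with $c=c_0$, $a=0$ and $b\in[0,b_0]$ satisfies
\[
\eta(3)-\eta(0)+\tfrac1{10}|\eta(0)|\ \ge\ C_0^{-1}\big(|z(0)|+|z(3)|\big)\,.
\]
\end{lemma}

\begin{proof}
Let $c_+\ge0$ be a sum of two non-zero bump functions supported in $(0,1)$ and in $(2,3)$. Let $c_-\ge0$ be a non-zero bump function supported in $(1,2)$. Put $c=c_+-\varepsilon c_-$, and let first $b=0$, so that $y$ is constant. We claim that, for small $\varepsilon>0$,
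\begin{equation}\label{eq:gain}
\int_0^3cx\,dt>0\qquad\text{whenever }(w(0),y)\ne0\,.
\end{equation}
Otherwise there are $\varepsilon_n\to0$ and trajectories $(x_n,y_n)$ which violate \eqref{eq:gain} and have $|(w_n(0),y_n)|=1$. A subsequence converges to a trajectory for $c_+$ with $\int c_+x\le0$. Thus $x=0$ where $c_+>0$. Since $|\dot x|$ does not change where $c_+=0$, we get $x\equiv0$. Then $0=\ddot x\ge c_+y$ forces $y=-1$. Hence $y_n\to-1$ and $\sup|\dot x_n|\to0$.

If $x_n$ had no zero in $(0,1)$, then $\dot x_n$ would change there by $|y_n|\int_0^1c_+$, which is impossible for large $n$. So $x_n$ has a zero $t'\in(0,1)$, and likewise a zero $t''\in(2,3)$. Since $x_n\nu_n=0$,
\[
|y_n|\int_{t'}^{t''}cx_n\,dt=-\int_{t'}^{t''}x_n\ddot x_n=\int_{t'}^{t''}\dot x_n^2\,dt\,.
\]
The last integral is positive, because $\ddot x_n\ge\varepsilon_n|y_n|c_-$ on $(1,2)$. Outside $[t',t'']$ we have $c\ge0$. So \eqref{eq:gain} holds for $x_n$, a contradiction.

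Fix such an $\varepsilon$ and call the resulting function $c_0$. For $b=0$ the left-hand side in the statement is positive on every non-zero trajectory. By homogeneity and compactness it is bounded below by a positive multiple of $|z(0)|$ for all small $b\ge0$. Finally $|z(3)|\le C|z(0)|$.
\end{proof}

We call the propagator $S=S_{0,b}$ for $c=c_0$ and $b\in[0,b_0]$ the \emph{detector}. Put $C_1=14C_0$.

\begin{corollary}\label{cor:det}
The following operators are $O((h/\delta^2)^\infty)$, uniformly in $h,\delta>0$ and $b\in[0,b_0]$:
\begin{enumerate}[(a)]
\item $\one_{\le\delta/2}\,S\,\one_{\ge\delta}$ and $\one_{\le-2\delta}\,S\,\one_{\ge-\delta}$;
\item $\one_{\le2\delta}(1-T_Z)S\,\one_{\ge-2\delta}$ and $\one_{\le2\delta}\,S(1-T_Z)\one_{\ge-2\delta}$, for any $Z\supset\{|z|\le C_1\delta\}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Put $\ell(z',z)=\eta'-\eta+|\eta|/10$. By Lemma \ref{lem:detcl}, Proposition \ref{prop:kernel} applies to the cone
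\[
\cC=\{a=0\,,\ \ell(z',z)\le(2C_0)^{-1}(|z|+|z'|)\}\,.
\]
By \eqref{eq:tail} we may insert next to each spectral projection the operator $T$ of the corresponding half-space, enlarged by $\delta/10$. In (b) we intersect $Z^c$ with the adjacent enlarged half-space. In (a) the resulting pairs $(z',z)$ have $\ell<0$ and $|z|+|z'|\ge\delta/2$. In (b) they have $\ell\le7\delta$ and $|z|+|z'|\ge C_1\delta$. In both cases they lie in $\cC$, and \eqref{eq:HS} gives the claim.
\end{proof}

\subsection{The telescope}\label{sec:tel}

We next describe one stage. It depends on a small parameter $\lambda>0$ and on a large integer $A$, which is fixed in Lemma \ref{lem:tel}. Rather than the force $F$, we prescribe the height $q$ of the reference ray above the wall.

\begin{setup}\label{setup}
Let $f\in C_c^\infty((0,1))$ and $e_0\in C_c^\infty((\frac14,\frac34))$ be non-negative with integral one, and let $f(1-t)=f(t)$. Put
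\[
r=\lambda^A\,,\qquad K=\lambda^{-3}\,,\qquad\mu=\frac{2K}{1+K}\,.
\]
On $-7\le t\le7$ we define the following functions.
\begin{enumerate}[(i)]
\item $c_\lambda(t)=\lambda\big(c_0(t+7)+c_0(t-4)\big)$ and $e_\lambda=\lambda e_0$.
\item The function $q_\lambda$ is even. It vanishes on $[-7,-4]$ and solves $\ddot q_\lambda=rf(t+4)+\lambda f(t+3)$ on $[-7,-2]$. On $[-2,0]$ it is obtained by gluing
\[
\tfrac12(3r+\lambda)+(r+\lambda)(t+2)\,,\qquad\lambda\big(2K^{-1}|t+1|+\tfrac12(t+1)^2\big)\,,\qquad\lambda\big(|t|-\tfrac14\mu t^2\big)
\]
with a fixed partition of unity. Its three members equal $1$ near $-2$, $-1$ and $0$ respectively, and each vanishes near the other two points. The first is supported in $t<-1$ and the third in $t>-1$.
\item $F_\lambda=-\ddot q_\lambda$ away from $t=0,\pm1$. Near each of these three times $F_\lambda$ is extended as a constant.
\end{enumerate}
\end{setup}

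The functions $F_\lambda$, $c_\lambda$, $e_\lambda$ and $e_\lambda q_\lambda$ are smooth, compactly supported in $(-7,7)$ and $O(\lambda)$ in every $C^m$. The ray $x=q_\lambda(t)$ lies on the wall during the two detectors. It leaves the wall tangentially and passes through $w=(r/2,r)$ at $t=-3$. It is then reflected transversally at $t=-1,0,1$, and lands symmetrically. Away from the three reflections, $q_\lambda$ is bounded below on $[-2,2]$ by a multiple of $\lambda$.

Until Section \ref{sec:bar} we use $\lambda y$ as the new variable $y$, so that the new momentum $\eta$ is the old one divided by $\lambda$. The propagator of \eqref{eq:H} across the stage is then
\[
U_\lambda=S\,Q\,S\,,
\]
where $S$ is the detector with $b=\lambda^2$, and the propagator $Q$ from $-4$ to $4$ commutes with $\hat\eta$. For fixed $\eta$, and up to a phase,
\[
Q=L_+\,\Gamma(\eta)\,L_-\,.
\]
The factors are the half-line propagators over $[3,4]$, $[-3,3]$ and $[-4,-3]$, for the force $-F_\lambda-\lambda^2e_0\eta$ and the matrix term $h\lambda e_0\Lambda$. We call $\Gamma(\eta)$ the \emph{telescope}. Put
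\[
W_0=\{|w|\le r/100\}\,,\qquad W_\mp=\{|w-(r/2,\pm r)|\le r/10\}\cup\{|w+(r/2,\pm r)|\le r/10\}\,.
\]

\begin{lemma}\label{lem:lift}
The operators $(1-T_{W_-})L_-T_{W_0}$ and $T_{W_0}L_+(1-T_{W_+})$ are $O((h/r^2)^\infty)$.
\end{lemma}

\begin{proof}
Consider a trajectory on $[0,1]$ with $c=0$ and force $rf$. Definition \ref{def:traj} gives
\[
-|\dot x(0)|+r\int_0^tf\ \le\ \dot x(t)\ \le\ |\dot x(0)|+r\int_0^tf\,.
\]
So if it starts in $W_0$, it ends within $r/20$ of $(r/2,r)$. Apply Proposition \ref{prop:kernel} with $a=-r$ and $y=\eta=y'=\eta'=0$, and then the one-dimensional form of \eqref{eq:HS}. This gives the first bound. The second follows by time reversal.
\end{proof}

From now on we often assume
\begin{equation}\label{eq:semicl}
h\le\lambda^{2A+1/4}\,.
\end{equation}
Then $h/r^2\le h^{1/(8A+1)}$. So $O((h/r^2)^\infty)=O(h^\infty)$, and fixed powers of $1/\lambda$ are harmless.

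\begin{lemma}\label{lem:tel}
If $A$ is large enough and $\lambda$ is small enough, then
\[
T_{W_+}\Gamma(\eta)T_{W_-}=O(h^\infty)\qquad\text{for }4\lambda r\le|\eta|\le r\,,
\]
uniformly in $\lambda$, $\eta$ and in $h$ satisfying \eqref{eq:semicl}.
\end{lemma}

\begin{proof}
We write $q$ and $F$ for $q_\lambda$ and $F_\lambda$.

\emph{Step 1: the rays.} Consider the reflected ray which starts at $t=-2$ from $(q(-2)+\sigma,\dot q(-2)+\zeta)$. Between reflections its deviation from $q$ has second derivative $-\lambda^2e_0\eta$. Near each reflection the force is constant. The time of impact is therefore a simple root of a quadratic polynomial, whose discriminant is at least $\lambda^8$ on the reference ray. It follows that there is a constant $B$, independent of $A$, with the following property. For $|(\sigma,\zeta,\eta)|\le\lambda^B$ the ray has exactly three reflections, and the reflection times and the deviations extend holomorphically to the complex ball of this radius, with modulus at most $2$.

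At a reflection with speed $v_0$, the linearized deviation changes by
\[
(\delta x,\delta\xi)\mapsto-\big(\delta x,\ \delta\xi-2Fv_0^{-1}\delta x\big)\,.
\]
By Setup \ref{setup}, $2F/v_0$ equals $-K$, $\mu$ and $-K$ at $t=-1$, $0$ and $1$. Up to the three changes of sign, the vector $(1,0)$ therefore evolves as
\[
(1,0)\to(1,K)\to(1+K,K)\to(1+K,-K)\to(1,-K)\to(1,0)\,,
\]
where the arrows alternate between reflections and flights. The linearized flow has determinant one. Hence the momentum at $t=2$ is
\begin{equation}\label{eq:xiout}
\dot q(2)-\zeta+\beta\eta+O\big(\lambda^{-2B}|(\sigma,\zeta,\eta)|^2\big)\,,\qquad\beta=\lambda^2\!\int\big(1+K(1-t)\big)e_0\,dt\ge\frac1{4\lambda}\,.
\end{equation}

Let $X_j(t,\sigma)$, $j=0,\dots,3$, be the four legs of the ray. We continue each of them through the wall for a time $\lambda^4$ beyond the adjacent times $-1,0,1$. The Jacobian $J_j=\partial_\sigma X_j$ is affine in $t$, and the computation above shows that $|J_j|\ge1$ on the reference ray before the continuation. After enlarging $B$, we have $|J_j|\ge1/2$ on all the continued legs, and each continued end lies in $x<0$. In particular there are no caustics.

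\emph{Step 2: geometric optics.} Let $|\zeta|,|\eta|\le r$, where $A>B$. Let $\chi\in C_c^\infty((-\frac12,\frac12))$ equal $1$ near $0$, and let $u\in\CC^d$ be a unit vector. We solve the equation on $[-2,2]$ with initial value
\begin{equation}\label{eq:plane}
\chi\big(\lambda^{-B}(x-q(-2))\big)\,e^{i(\dot q(-2)+\zeta)x/h}\,u
\end{equation}
by the ansatz $\sum_{j=0}^3e^{i\Theta_j/h}\sum_nh^n\alpha_{j,n}$. Here $\Theta_j$ is the action along the $j$-th leg. Thus on the wall, consecutive phases agree and their $x$-derivatives are opposite, of modulus at least $\lambda^4$. The matrix term acts only while the legs are far from the wall, and it multiplies the amplitudes by a unitary matrix depending only on $t$. Apart from this factor, the transport equations in the coordinates $(t,\sigma)$ are
\[
\partial_t\big(|J_j|^{1/2}\alpha_{j,n}\big)=\frac i2\,|J_j|^{1/2}\big(J_j^{-1}\partial_\sigma\big)^2\alpha_{j,n-1}\,.
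\]
The initial values for $j\ge1$ are prescribed on the wall by \eqref{eq:bc}:
\begin{align*}
\Pi(\alpha_{j,n}+\alpha_{j-1,n})&=0\,,\\
(1-\Pi)\big(\partial_x\Theta_j\,(\alpha_{j,n}-\alpha_{j-1,n})-i\partial_x(\alpha_{j,n-1}+\alpha_{j-1,n-1})\big)&=0\,.
\end{align*}
By induction, $\alpha_{j,n}$ is a sum of derivatives $\chi^{(l)}(\lambda^{-B}\sigma)$, $l\le2n$, with coefficients holomorphic in $(t,\sigma)$. Passing from $n-1$ to $n$ requires a bounded number of differentiations, integrations in $t$, and multiplications by holomorphic functions bounded by a fixed power of $1/\lambda$. These functions are defined on neighbourhoods whose size is a fixed power of $\lambda$. Cauchy's inequalities therefore give $B'\ge2B$, independent of $A$ and $n$, such that
\[
|\partial_x^m\alpha_{j,n}|\le C_{m,n}\lambda^{-B'(1+m+n)}\,,\qquad|\partial_x^m\Theta_j|\le C_m\lambda^{-B'm}\quad(m\ge1)\,.
\]
The same bounds hold for one further derivative in $t$, at the cost of a fixed power of $\lambda$.

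We now fix $A>3B'+1$. Then $h\lambda^{-B'}\le h^{1/2}$. A truncation of the series thus satisfies the equation and the boundary condition up to any prescribed power of $h$. The error in the Neumann part is removed by subtracting it, multiplied by $x$ and a cutoff. By Duhamel's formula, the true solution at $t=2$ equals $\alpha e^{i\Theta/h}$ up to that power of $h$, where $\Theta=\Theta_3(2,\cdot)$ and $|\partial_x^m\alpha|\le C_m\lambda^{-B'(1+m)}$.

The ray which arrives at a point with $|x-q(2)|\le r$ has $|\sigma|\le C\lambda^{-B'}r$. So \eqref{eq:xiout} gives, at these points and for small $\lambda$,
\begin{equation}\label{eq:phase}
|\Theta'(x)-\dot q(2)+\zeta-\beta\eta|\le r/10\,,\qquad|\Theta''(x)|\le1\,.
\end{equation}

\emph{Step 3: conclusion.} By \eqref{eq:HS} it suffices to show that $\langle\phi_{w'},\Gamma(\eta)\phi_w\rangle=O(h^\infty)$ for $|w-(r/2,r)|\le r/10$ and $|w'-(r/2,-r)|\le r/10$. On $[-3,-2]$ the evolution of $\phi_w$ on the whole line is a Gaussian of width $O(\sqrt h)$, whose centre stays above $x=r/4$. Up to $O(h^\infty)$ it is therefore also the evolution on the half-line. The same holds for the backward evolution of $\phi_{w'}$ on $[2,3]$. We obtain Gaussians $\varphi$ at $t=-2$ and $\varphi'$ at $t=2$. Their centres differ from $(q,\dot q)$ by at most $r/5$ in position and $r/10$ in momentum.

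By Fourier inversion, $\varphi$ is up to $O(h^\infty)$ a superposition of the functions \eqref{eq:plane} with $|\zeta|\le r/5$, with total weight bounded by a power of $1/h$. It remains to pair $\alpha e^{i\Theta/h}$ with $\varphi'$, and we may cut off smoothly to $|x-q(2)|\le r$. Let $(x',\xi')$ be the centre of $\varphi'$. Since $|\beta\eta|\ge r$, the bound \eqref{eq:phase} gives $|\Theta'-\xi'|\ge r/2$. In the variable $(x-x')/\sqrt h$, the phase $(\Theta-\xi'x)/h$ thus has first derivative at least $r/(2\sqrt h)$ in modulus and bounded higher derivatives. The amplitude is a Schwartz function, bounded in all seminorms by a fixed power of $1/h$. Repeated integration by parts gives $O(h^\infty)$.
\end{proof}

We can now describe the effect of a whole stage. Put $\delta_0=r/(100C_1)$.

\begin{proposition}\label{prop:stage}
The following estimates hold uniformly for small $\lambda$. For all $h,\delta>0$,
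\begin{equation}\label{eq:st1}
\one_{\le\delta/4}\,U_\lambda\,\one_{\ge\delta}=O\big((h/\delta^2)^\infty\big)\,.
\end{equation}
If \eqref{eq:semicl} holds, then
\begin{align}
\one_{\le-10^{-A-1}\delta_0}\,U_\lambda\,\one_{\ge-\delta_0}&=O(h^\infty)\,,\label{eq:st2}\\
\|\one_{\le\delta_0}\,U_\lambda\,\one_{\ge-\delta_0}\|&\le C\big(\lambda^{2A+1}/h\big)^{1/2}+O(h^\infty)\,.\label{eq:st3}
\end{align}
\end{proposition}

\begin{proof}
Since $Q$ commutes with $\hat\eta$, \eqref{eq:st1} follows by applying Corollary \ref{cor:det}(a) twice.

Assume \eqref{eq:semicl}, and write $\equiv$ for equality up to $O(h^\infty)$. Put $E=\one_{[-2\delta_0,2\delta_0]}$ and $T_y=T_{\{|y|\le r/100\}}$. We apply Corollary \ref{cor:det}(a) and then (b). In (b) we take $Z=W_0\times\{|y|\le r/100\}$ for the first detector and $Z=W_0\times\RR^2$ for the second. This gives
\[
\one_{\le\delta_0}U_\lambda\one_{\ge-\delta_0}\equiv\one_{\le\delta_0}S\,EQE\,S\,\one_{\ge-\delta_0}\equiv\one_{\le\delta_0}S\,\big(T_{W_0}QT_{W_0}E\big)\,T_y\,S\,\one_{\ge-\delta_0}\,.
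\]
By Lemmas \ref{lem:lift} and \ref{lem:tel}, we may replace $E$ in the bracket by $E'=\one_{[-4\lambda r,4\lambda r]}$. This projection commutes with $T_{W_0}QT_{W_0}$. Placing it on the right and using \eqref{eq:unc} for $E'T_y$, we obtain \eqref{eq:st3}. Placing it on the left, multiplying by $\one_{\le-10^{-A-1}\delta_0}$ and using Corollary \ref{cor:det}(a), we obtain \eqref{eq:st2}. Here we used that $8\lambda r\le10^{-A-1}\delta_0$ for small $\lambda$.
\end{proof}

\subsection{Infinitely many stages}\label{sec:bar}

We return to the original variable $y$ and to $b=1$. Fix a large integer $k_0$. For $k\ge k_0$ put $\lambda_k=10^{-k}$ and $I_k=[-\frac1k,-\frac1{k+1}]$. Parametrize $I_k$ affinely by $t\in[-7,7]$, so that $ds/dt=\Delta_k=(14k(k+1))^{-1}$. On $I_k$ set
\[
F=\Delta_k^{-1}F_{\lambda_k}\,,\qquad c=\Delta_k^{-2}c_{\lambda_k}\,,\qquad e=\Delta_k^{-1}e_{\lambda_k}\,,\qquad q=\Delta_kq_{\lambda_k}\,.
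\]
For $s\le-1/k_0$ set $c=e=0$ and $F(s)=-\lambda_{k_0}f(k_0s+2)$, and continue $q$ by $\ddot q=-F$. Then $q>0$ for $s\le-2/k_0$. Finally let all four functions vanish at $s=0$, and extend $F,c,q$ evenly and $e$ oddly.

Since $\lambda_k$ decays faster than any power of $\Delta_k$, the functions $F,c,e,eq$ are smooth and vanish to infinite order at $s=0$. They tend to zero in $C_c^\infty(\RR)$ as $k_0\to\infty$. Also $q$ and $\dot q$ are $O(|s|^\infty)$ at $s=0$.

\begin{theorem}\label{thm:barrier}
If $k_0$ is large, there is $\theta>0$ such that, for all $\Pi$ and $\Lambda$,
\[
\one_{\le\theta}\,U(s_+,s_-)\,\one_{\ge-\theta}=O(h^\infty)\qquad(h\to0)\,,
\]
uniformly for $s_-\le-1/k_0$ and $s_+\ge1/k_0$.
\end{theorem}

\begin{proof}
The dilation of $(x,y)$ by $\Delta_k$ preserves $\hat\eta$. It turns the propagator $U_k$ over $I_k$ into $U_{\lambda_k}$, with $h$ replaced by $h_k=h/\Delta_k$. In the original variables the threshold $\delta_0$ becomes
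\[
\theta_k=\lambda_k^{A+1}/(100C_1)\,,\qquad\text{so that}\qquad\theta_{k+1}=10^{-A-1}\theta_k\,.
\]
Put $\theta=\theta_{k_0}$. Let $\psi=\one_{\ge-\theta}\psi$ be a unit vector and $\psi_k=U(-1/k,s_-)\psi$. Let $k_h$ be the largest $k$ with $h_k\le\lambda_k^{2A+1/4}$. Then $k_h$ is comparable to $\log(1/h)$, and $\lambda_{k_h}\le h^{\varepsilon}$ for some fixed $\varepsilon>0$. For $k\le k_h$, condition \eqref{eq:semicl} holds and $O(h_k^\infty)=O(h^\infty)$.

Since $\hat\eta$ is conserved before $-1/k_0$, we have $\one_{\le-\theta_{k_0}}\psi_{k_0}=0$. By \eqref{eq:st2} and induction,
\[
\one_{\le-\theta_k}\psi_k=O(h^\infty)\qquad\text{for }k\le k_h\,.
\]
Put $n_k=\|\one_{\le\theta_k}\psi_k\|$, and split $\psi_k$ spectrally at $\pm\theta_k$. The last estimate, \eqref{eq:st3} and \eqref{eq:st1} give
\[
n_{k+1}\le C\big(\lambda_k^{2A+1}/h_k\big)^{1/2}n_k+O(h^\infty)\qquad\text{for }k\le k_h\,.
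\]
Fix $N$. If $h$ is small, the last $N$ indices $k\le k_h$ satisfy $h_k\ge\lambda_k^{2A+1/2}$. For these indices the factor in front of $n_k$ is at most $C\lambda_k^{1/4}\le C_Nh^{\varepsilon/4}$. Hence $n_{k_h+1}=O(h^{N\varepsilon/4})$. As $N$ is arbitrary, $n_{k_h+1}=O(h^\infty)$.

The remaining stages cannot undo this gain of momentum. For $k>k_h$ put $\vartheta_k=4^{k_h+1-k}\theta_{k_h+1}$, and apply \eqref{eq:st1} with $\delta=\vartheta_k/\lambda_k$. From one index to the next, $\delta$ grows by the factor $5/2$ and $h_k$ by a factor at most $2$. Therefore $h_k/\delta^2\le C\lambda_{k_h}^{1/4}2^{k_h-k}$. The errors are summable, and $\one_{\le\vartheta_k}\psi_k=O(h^\infty)$ uniformly in $k>k_h$. Letting $k\to\infty$, we obtain
\[
\one_{\le0}\,U(0,s_-)\,\one_{\ge-\theta}=O(h^\infty)\,.
\]

The map $\psi(s)\mapsto\overline{\psi(-s)}$ reverses $\hat\eta$. It preserves the equation, except that $(\Pi,\Lambda)$ becomes $(\overline\Pi,-\overline\Lambda)$. So we also have $\one_{\ge0}U(0,s_+)\one_{\le\theta}=O(h^\infty)$. To conclude, insert $1=\one_{\le0}+\one_{\ge0}$ in $U(s_+,s_-)=U(0,s_+)^*U(0,s_-)$.
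\end{proof}

Complex conjugation shows that Theorem \ref{thm:barrier} also holds for $h<0$, with $\hat\eta=-ih\partial_y$ as before.

\section{Propagators and states of quantum fields}\label{sec:QFT}

We now realize \eqref{eq:H} as the null reduction of the Dirac and Klein--Gordon equations. Throughout, $F,c,e,q$ and $\theta$ are those of Section \ref{sec:bar}, with $k_0$ large.

\subsection{The spacetime and the ray}

Put $V=(F(s)-c(s)y)x$ and $Y=e(s)(x-q(s))$. We define
\[
\M=\{(s,v,x,y)\in\RR^4\ |\ |s|<1\,,\ x\ge0\}\,,\qquad g=-2\,ds\,(dv+V\,ds)+dx^2+(dy-Y\,ds)^2\,.
\]
With $E=\partial_s+Y\partial_y-V\partial_v$, the inverse metric is $-2E\,\partial_v+\partial_x^2+\partial_y^2$. The four fields $E,\partial_v,\partial_x,\partial_y$ form a global frame, which we use to trivialize the spinor bundle. They are divergence free. The null field $\partial_v$ is parallel and tangent to the boundary, and we declare it future directed. The scalar curvature vanishes. The boundary $\{x=0\}$ is timelike, with unit normal $\partial_x$.

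\begin{lemma}\label{lem:gh}
For large $k_0$, the spacetime $(\M,g)$ is globally hyperbolic.
\end{lemma}

\begin{proof}
Write $X=(x,y)$ and $\tau=v+s(1+|X|^2)/20$. A future directed causal vector is either a positive multiple of $\partial_v$, or it can be normalized by $\dot s=1$. In the second case
\[
\varrho:=\dot v+V+Y^2/2\ \ge\ |\dot X|^2/4\,.
\]
For large $k_0$ we have $|V|+Y^2\le(1+|X|^2)/80$. Using $|X||\dot X|/10\le|X|^2/40+|\dot X|^2/10$, we get
\[
\dot\tau\ge\varrho/2+(1+|X|^2)/80\,.
\]
So in both cases the Euclidean length of the vector is at most $C\dot\tau$, with $C$ independent of $k_0$. Thus there are no closed causal curves. The causal curves between two points have bounded Euclidean length and stay in a closed slab, so causal diamonds are compact by the limit curve theorem. The same bound shows that $t=\tau+\tan(\pi s/2)$ is a Cauchy temporal function.
\end{proof}

Consider the curve in $T^*\M$ given by
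\begin{equation}\label{eq:ray}
x=q(s)\,,\quad y=0\,,\quad v=\int_0^s\big(\tfrac12\dot q^2-Fq\big)\,,\qquad\zeta=-\big(\tfrac12\dot q^2+Fq\big)ds-dv+\dot q\,dx\,.
\end{equation}
Let $(p_\pm,\zeta_\pm)$ be its values at $s=\pm1/2$. The points $p_\pm$ lie in the interior.

\begin{lemma}\label{lem:ray}
The curve \eqref{eq:ray} is a generalized bicharacteristic.
\end{lemma}

\begin{proof}
For null covectors with $dv$-component $-1$, Hamilton's equations read
\[
\dot x=\xi\,,\qquad\dot\xi=-F+cy-e\eta\,,\qquad\dot y=\eta+e(x-q)\,,\qquad\dot\eta=cx\,,
\]
together with the equations which fix $v$ and the $ds$-component. Since $cq=0$, the curve solves them away from the three reflections of each stage. These reflections are transversal, and each of them is isolated. At every other zero of $q$ we have $\dot q=F=0$. There the Hamilton field coincides with the gliding field, and the curve is differentiable with this derivative. This includes $s=0$, because $q$ and $\dot q$ are $O(|s|^\infty)$.
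\end{proof}

\subsection{Reduction of the field equations}

Let $\Dir$ be the Dirac operator. Write $\gamma_E,\gamma_v,\gamma_x,\gamma_y$ for Clifford multiplication by the frame. The boundary conditions of \cite[Section 3.2]{DGM} are $\mathcal J\Psi=\Psi$ on $\partial\M$. Here $\mathcal J=\pm i\gamma_x$ in the MIT case, and $\mathcal J=\pm\gamma_x\mathcal G$ in the chiral case, where $\mathcal G$ is the chirality operator.

Let $\G^+$ be the retarded Green operator of one of the problems in Theorem \ref{thm:main}, and let $\G$ be the causal propagator. For a smooth source $\f$ with compact support in the interior, $\Psi=\G^+\f$ is smooth, satisfies the boundary condition and is supported in $J^+(\supp\f)$. See \cite{GM}, \cite[Section 2.5]{DGM} for Dirac fields and \cite{CS,CDJ} for scalar fields. We put
\[
\Phi=\gamma_v\Psi\quad\text{for Dirac fields}\,,\qquad\Phi=\partial_v\Psi\quad\text{for scalar fields}\,.
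\]
In the Dirac case we set $m=0$.

\begin{lemma}\label{lem:red}
The function $\Phi$ takes values in a fixed Hermitian space $\CC^d$ and is bounded in $L^2(dv\,dx\,dy)$, uniformly in $s$. For suitable $\Pi$ and $\Lambda$ it satisfies \eqref{eq:bc} and
\begin{equation}\label{eq:red}
\big(-2\partial_v(E+ie\Lambda)+\partial_x^2+\partial_y^2-m^2\big)\Phi=D_1\f\,.
\end{equation}
Outside $\supp\f$ we have $\partial_v\Psi=D_2\Phi$. Here $D_1$ and $D_2$ are differential operators independent of $\f$.
\end{lemma}

\begin{proof}
For scalar fields the equations hold with $d=1$, $\Lambda=0$, $D_1=\partial_v$ and $D_2=1$.

For Dirac fields, $\Phi$ takes values in $\ker\gamma_v\cong\CC^2$. We give this space a scalar product invariant under the finite group generated by $i,\gamma_x,\gamma_y,\mathcal G$. Since $\partial_v$ is parallel, the spin connection is a combination of $\gamma_x\gamma_y$, $\gamma_v\gamma_x$ and $\gamma_v\gamma_y$. The last two vanish on $\ker\gamma_v$. Koszul's formula gives $g(\nabla\partial_x,\partial_y)=-\frac12e\,ds$. So on $\ker\gamma_v$ the connection is $d+ie\Lambda\,ds$, where $\Lambda=\pm\frac i4\gamma_x\gamma_y$ is Hermitian. Applying $\gamma_v$ to $\Dir^2\Psi=\Dir\f$ and using the Lichnerowicz formula, we obtain \eqref{eq:red} with $D_1=-\gamma_v\Dir$.

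Outside $\supp\f$, the equation $\gamma_v\Dir\Psi=0$ reads
\begin{equation}\label{eq:constraint}
\gamma_x\partial_x\Phi=-\gamma_v\gamma_E\partial_v\Psi-\gamma_y\partial_y\Phi\,.
\end{equation}
Since $\gamma_v\gamma_E+\gamma_E\gamma_v=2$, it gives $2\partial_v\Psi=(\gamma_E\partial_v-\gamma_x\partial_x-\gamma_y\partial_y)\Phi$. This defines $D_2$.

We turn to the boundary condition, which becomes a mixed one as in the Riemannian case \cite{BG}. Let $\epsilon=-1$ for MIT and $\epsilon=1$ for chiral conditions. Then $\mathcal J\gamma(Z)=\epsilon\gamma(Z)\mathcal J$ for $Z$ tangent to $\partial\M$, and $\mathcal J\gamma_x=-\epsilon\gamma_x\mathcal J$. On the boundary we therefore have $\mathcal J\Phi=\epsilon\Phi$. The right-hand side of \eqref{eq:constraint} is fixed by $\mathcal J$ there, so $\mathcal J\partial_x\Phi=-\epsilon\partial_x\Phi$. This is \eqref{eq:bc} with $\Pi=(1-\epsilon\mathcal J)/2$.

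For the $L^2$ bound we use the Dirac current, respectively the energy current of the Killing field $\partial_v$. It is causal, has no flux through $\partial\M$, and is divergence free outside the compact set $\supp\f$. Its flux density through $\{s=s_1\}$ is comparable to $|\Phi|^2$. Apply the divergence theorem in $\{s\le s_1,\ t\le T\}$, where $\Psi$ has compact support. The flux through $\{t=T\}$ has the favourable sign. Letting $T\to\infty$ gives a bound independent of $s_1$.
\end{proof}

\begin{proposition}\label{prop:WF}
Let $p,p'$ be interior points with $s(p')<-1/k_0$ and $s(p)>1/k_0$. Let $\zeta,\zeta'$ be covectors at $p,p'$ with non-zero $dv$-components. If
\[
-\zeta'(\partial_y)/\zeta'(\partial_v)>-\theta\qquad\text{and}\qquad-\zeta(\partial_y)/\zeta(\partial_v)<\theta\,,
\]
then $(p,p',\zeta,-\zeta')\notin\WF(\G)$.
\end{proposition}

\begin{proof}
Expand $\Phi$ in the modes $e^{-iv/h}$, $h\in\RR\setminus0$. On such a mode the operator in \eqref{eq:red} becomes $2h^{-2}(ih\partial_s-H(s))-m^2$, with $H$ as in \eqref{eq:H}. Smooth compactly supported functions satisfying \eqref{eq:bc} are dense in $D(\cN)$. By Lemma \ref{lem:red}, almost every mode of $\Phi$ is therefore a weak solution, and it vanishes for $s$ near $-1$. Lemma \ref{lem:wp} gives $\partial_v\Phi=-\frac12\,\mathcal UD_1\f$, where $\mathcal U$ acts on the mode $h$ by
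\[
(\mathcal Uu)_h(s)=\int_{-1}^se^{-im^2h(s-s')/2}\,U(s,s')\,u_h(s')\,ds'\,.
\]
The operator $\mathcal U$ is bounded on $L^2(\M)$.

Let $u$ and $u'$ be fixed cutoffs near $p$ and $p'$, multiplied by $e^{i\omega\langle\zeta,\cdot\rangle}$ and $e^{i\omega\langle\zeta',\cdot\rangle}$ in our coordinates, and let $\omega\to\infty$. Up to $O(\omega^{-\infty})$ in $L^2$, both functions contain only modes with $|h|\le C/\omega$. To the same accuracy, $u'$ has $\hat\eta\ge-\theta$ and $u$ has $\hat\eta\le\theta$. Theorem \ref{thm:barrier} gives $\langle u,\mathcal Uu'\rangle=O(\omega^{-\infty})$, locally uniformly in $(\zeta,\zeta')$. Hence $(p,p',\zeta,-\zeta')\notin\WF(\mathcal U)$.

Near $(p,p')$ the kernel of $\partial_v^2\G^+$ is that of $-\frac12D_2\,\mathcal UD_1$. Differential operators do not enlarge wave front sets, and $\partial_v^2$ is elliptic at $(p,p',\zeta,-\zeta')$. This proves the claim for $\G^+$. The advanced kernel vanishes near $(p,p')$, because $s$ does not decrease along future directed causal curves.
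\end{proof}

\subsection{Hadamard states}

The algebra of Dirac fields is generated by elements $\Xi(\f)$, which depend linearly on a test section $\f$ of the sum of the spinor and cospinor bundles \cite[Sections 3.4 and 3.5]{DGM}. We write the two-point distribution of a state in bilinear form, $\omega^{(2)}(\f_1,\f_2)=\omega(\Xi(\f_1)\Xi(\f_2))$. The canonical relations say that
\begin{equation}\label{eq:CAR}
\omega^{(2)}(\f_1,\f_2)\pm\omega^{(2)}(\f_2,\f_1)=\mathsf E(\f_1,\f_2)\,,
\end{equation}
with the upper sign for Dirac fields and the lower sign for scalar fields. The components of $\mathsf E$ are smooth linear combinations of those of $\G$ and of its complex conjugate.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemmas \ref{lem:gh} and \ref{lem:ray}, $(\M,g)$ is globally hyperbolic and $(p_-,\zeta_-)\sim(p_+,\zeta_+)$. The covectors $\pm\zeta_+$ and $\pm\zeta_-$ have non-zero $dv$-component and zero $dy$-component. So (i) follows from Proposition \ref{prop:WF}.

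Suppose that a state satisfies \eqref{eq:Had}. Choose the common sign of $\zeta_\pm$ so that they are future directed. Then $P=(p_+,p_-,\zeta_+,-\zeta_-)$ belongs to $\WF(\omega^{(2)})$. By \eqref{eq:Had}, every point in the wave front set of the transposed distribution has a past directed first covector. So $P$ does not belong to it, and \eqref{eq:CAR} gives $P\in\WF(\mathsf E)$. But by (i), $P$ lies neither in $\WF(\G)$ nor in $\WF(\overline\G)$. This contradiction proves (ii).
\end{proof}

\begin{remark}
The wave front set of $\G$ is closed. By geometric optics it contains every pair of interior covectors joined by a ray with finitely many transversal reflections. In general it therefore lies between the closure of this relation and the Melrose--Sj\"ostrand relation. We have shown that the second inclusion can be strict. We do not know whether the first can be strict as well. Our metric depends on time, and the proof does not cover static spacetimes.
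\end{remark}

The phenomenon does not depend on the behaviour of the metric at infinity, as our last result shows.

\begin{corollary}\label{cor:compact}
Let $g_0=-2\,ds\,dv+dx^2+dy^2$ on $\{x\ge0\}\subset\RR^4$. There are globally hyperbolic metrics $\tilde g$, equal to $g_0$ outside a fixed compact set and arbitrarily close to $g_0$ in $C^\infty$, for which the conclusions of Theorem \ref{thm:main} hold.
\end{corollary}

\begin{proof}
The formula for $g$ makes sense for all $s\in\RR$, and $g\to g_0$ in $C^\infty_{\rm loc}$ as $k_0\to\infty$. Put $\tilde g=g_0+\chi(g-g_0)$, where $\chi\in C_c^\infty$ equals $1$ on a large ball $\mathcal B$. For large $k_0$, the Euclidean length of a $\tilde g$-causal curve is bounded by a fixed multiple of the increment of $s+v$. So $\tilde g$ is globally hyperbolic.

Let $K_\pm$ be small compact neighbourhoods of $p_\pm$, and let $\mathcal D=J^+_{\tilde g}(K_-)\cap J^-_{\tilde g}(K_+)$. This set is bounded independently of $k_0$ and $\mathcal B$. For large $\mathcal B$ it thus lies in $\mathcal B$, and hence in $\M$, since $s$ is monotone along causal curves in $\mathcal B$. Let $\chi_1\in C_c^\infty(\M)$ equal $1$ near $\mathcal D$, with $\partial_x\chi_1=0$ on $\partial\M$ and with support in a fixed bounded set. By the length bound in Lemma \ref{lem:gh}, we can choose $\mathcal B$ so that it contains all $g$-causal curves from $K_-$ to $\supp\chi_1$.

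Let $\supp\f\subset K_-$. Then $\chi_1\G^+\f$ is compactly supported and satisfies the boundary condition. It solves the field equation for $\tilde g$ with a source $\f+\f'$, where $\supp\f'\subset J^+_{\tilde g}(K_-)\setminus\mathcal D$. This set does not meet $J^-_{\tilde g}(K_+)$. Hence the retarded kernels of $g$ and $\tilde g$ agree near $(p_+,p_-)$, while both advanced kernels vanish there. The ray \eqref{eq:ray} between $p_-$ and $p_+$ lies in $\mathcal B$. So (i) holds for $\tilde g$, and (ii) follows from it as before.
\end{proof}

\end{document}
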